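\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[a4paper,margin=2cm]{geometry}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Stability of the Brown measure without freeness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

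\begin{abstract}
The eigenvalues of a non-selfadjoint polynomial $P(A_1,\dots,A_n)$ in large matrices need not follow the Brown measure of its limit in $*$-moments. We show that this failure either comes from a single variable or disappears after a negligible change in the relative position of the matrices. The $A_i$ are arbitrary bounded matrices which converge jointly in $*$-moments, and neither freeness nor normality is assumed. Unless $P$ is isospectral to a polynomial in one variable, conjugating each $A_i$ by a random unitary which differs from the identity by rank $o(N)$ and norm $o(1)$ makes the eigenvalue distribution converge almost surely to the Brown measure. For polynomials in families of matrices and their adjoints the same holds outside the polynomial hull of the \emph{fixed spectrum}, a compact set which depends only on the limit distribution. The main tool is a marriage theorem for linearizations which produces bounded inverses. Several examples show the scope and the sharpness of the results.
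\end{abstract}

\keywords{Brown measure, free probability, linearization, non-normal matrices}
\subjclass[2020]{Primary: 46L54. Secondary: 60B20, 15A22.}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Outline}
Linearization and subordination reduce the distribution of a selfadjoint polynomial in free random variables to a finite system of equations \cite{BMS}. Lehner and Szpojankowski \cite{LS} used Boolean cumulants to derive such a system for the resolvent of any polynomial, selfadjoint or not, near infinity. In the selfadjoint case this determines the limiting eigenvalue distribution of every matrix model. In general the natural candidate is the Brown measure \cite{Brown}, which can also be computed by subordination \cite{BSS}. However, the Brown measure is discontinuous in $*$-moments, and so it need not describe the matrices. The nilpotent Jordan block $J_N$ converges to a Haar unitary, although all its eigenvalues are zero.

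Earlier positive results are of two kinds. The first kind treats independent random matrices, as in the conjecture of Belinschi, \'Sniady and Speicher \cite[Section~7]{BSS}. It includes the single ring theorem and its deformations \cite{GKZ,RV,HZ}, sums of Haar unitaries \cite{BD}, and quadratic polynomials in Ginibre matrices \cite{CGH}. Recently Han \cite{Han1} treated Ginibre polynomials of any degree, and Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} all GUE polynomials. Han \cite{Han2} extended the latter result to Wigner and i.i.d.\ matrices under density and moment assumptions. The second kind goes back to \'Sniady \cite{Sniady}, see also \cite{GWZ}. It allows arbitrary matrices, but adds a small Gaussian matrix of full rank, which destroys their spectra.

Here we allow arbitrary matrices and keep each of them exactly as it is, up to unitary equivalence. Only their relative position is changed, and only by a negligible amount.

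\begin{definition}
Let $1\le m\le N$ and $0<\epsilon\le1$. An \emph{$(m,\epsilon)$-rotation} is the random unitary $N\times N$ matrix
\[
W=V\diag(e^{i\theta_1},\dots,e^{i\theta_m},1,\dots,1)V^*,
\]
where $V$ is Haar distributed, the $\theta_j$ are uniform on $[-\epsilon,\epsilon]$, and all of these are independent. Thus $\rk(W-1)\le m$ and $\|W-1\|\le\epsilon$. A sequence $(m_N,\epsilon_N)$ is \emph{negligible} if $m_N\log(e/\epsilon_N)=o(N)$.
\end{definition}

Such rotations cannot move the eigenvalues of a polynomial in one variable. We have to exclude this case, also when it is disguised.

\begin{definition}\label{def:deg}
Let $a=(a_1,\dots,a_n)$ be operators. We call $a_i$ \emph{algebraic} if a nonzero polynomial annihilates it. A tuple $Z$ of square matrices of equal size is \emph{admissible} if, for each $j$, every polynomial which annihilates $a_j$ also annihilates $Z_j$.

A polynomial $P\in\IC\langle X_1,\dots,X_n\rangle$ is \emph{degenerate} for $a$ if there are a non-algebraic $a_i$ and a nonconstant $f\in\IC[t]$ such that $P(Z)$ and $f(Z_i)$ have the same characteristic polynomial for all admissible $Z$.
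\end{definition}

If no $a_i$ is algebraic, the degenerate polynomials are just the nonconstant polynomials in a single variable (Lemma~\ref{lem:nonalg}). Throughout, sequences of deterministic matrices are uniformly bounded in operator norm, and limits lie in a tracial von Neumann algebra.

\begin{theorem}[Stability of the Brown measure]\label{thm:main}
Let the deterministic matrices $A_{N,1},\dots,A_{N,n}$ converge in joint $*$-distribution to $a=(a_1,\dots,a_n)$, and let $P$ be non-degenerate for $a$. Then there is a sequence $k_N=o(N)$ with the following property. If $(m_N,\epsilon_N)$ is negligible, $m_N\ge k_N$, and $W_{N,1},\dots,W_{N,n}$ are independent $(m_N,\epsilon_N)$-rotations, then the eigenvalue distribution of
\[
P(W_{N,1}A_{N,1}W_{N,1}^*,\dots,W_{N,n}A_{N,n}W_{N,n}^*)
\]
converges weakly, almost surely, to the Brown measure of $P(a)$.
\end{theorem}

The $a_i$ may commute, coincide, or satisfy any other relations. We make no assumption on small singular values, and the matrices may be exponentially ill-conditioned on open sets of spectral parameters. The rotations cannot be omitted, and there is no universal choice of $k_N$, see Section~\ref{ssec:sharp}.

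The proof has three steps.
\begin{enumerate}[(i)]
\item Show that a random perturbation of small rank gives essentially the same determinant as the best such perturbation.
\item Find a good perturbation by an augmenting path argument for a linearization.
\item Use subharmonicity to continue the resulting estimate from infinity.
\end{enumerate}
Step (i) rests on inequalities of Mahler type \cite{Mahler}. The paths in (ii) are a metric version of the Wong sequences of \cite{IKQS}. Step (iii) adapts the familiar argument for a single deterministic matrix, see \cite{Tilli}.

Section~\ref{sec:prelim} fixes notation. Sections~\ref{sec:rank}, \ref{sec:hall} and~\ref{sec:transfer} carry out the three steps and prove the general Theorem~\ref{thm:general} below. Section~\ref{sec:dich} deduces Theorem~\ref{thm:main}, and Section~\ref{sec:ex} is devoted to examples. The linearization is constructed in Appendix~\ref{app:lin}.

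\subsection{The fixed spectrum of general polynomials}
Let $a=(a_1,\dots,a_q)$ be any tuple, and let $P(a,x)$ be a non-commutative polynomial in the $a_j$ and in $x_1^{\pm1},\dots,x_n^{\pm1}$. Adjoints are covered by listing them among the $a_j$.

\begin{definition}
The \emph{fixed spectrum} of $P$ is the compact set
\[
\Sigma=\bigcap_{x}\sigma\bigl(P(a,x)\bigr),
\]
where $x$ runs over all tuples of invertible elements in all tracial von Neumann algebras which contain $W^*(a)$, with the trace preserved. We write $\Omega$ for the unbounded component of $\IC\setminus\Sigma$.
\end{definition}

The name comes from decentralized control \cite{WD}. Up to a countable set, $\Sigma$ is computed from any linearization by the rank test of Theorem~\ref{thm:hall}, which is modelled on the test of Anderson and Clements \cite{AC}.

\begin{theorem}[General polynomials]\label{thm:general}
Let the deterministic tuples $A_N$ converge to $a$ in $*$-distribution.
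\begin{enumerate}[(i)]
\item Let $U_N$ be deterministic $n$-tuples of unitaries such that $(A_N,U_N)$ converges to $(a,u)$ in $*$-distribution. There is $k_N=o(N)$ such that, for all rotations $W_N$ as in Theorem~\ref{thm:main}, the matrices $T_N=P(A_N,U_NW_N)$ almost surely satisfy
\begin{equation}\label{eq:conv}
\tfrac1N\log|\det(T_N-z)|\longrightarrow\log\Delta\bigl(P(a,u)-z\bigr)\quad\text{in }L^1_{\rm loc}(\Omega).
\end{equation}
\item If $U_N$ consists of independent Haar unitaries, then \eqref{eq:conv} holds almost surely for $T_N=P(A_N,U_N)$, with $u$ a family of Haar unitaries which are $*$-free from each other and from $a$.
\end{enumerate}
In both cases the eigenvalue distribution of $T_N$ converges vaguely on $\Omega$ to the Brown measure of $P(a,u)$. If $\IC\setminus\Omega$ has area zero, it converges weakly on $\IC$.
\end{theorem}

Here $\Delta$ is the Fuglede--Kadison determinant and tuples are multiplied componentwise. The random matrices for different $N$ may be coupled arbitrarily. In the free case, which is the setting of \cite{LS,BSS}, we obtain the following consequence.

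\begin{corollary}\label{cor:free}
Let $A_{N,i}\to a_i$ in $*$-distribution for each $i$, take the $a_i$ to be $*$-free, and let $P$ be non-degenerate for $a$. For independent Haar unitaries $U_{N,i}$, the eigenvalue distribution of $P(U_{N,1}A_{N,1}U_{N,1}^*,\dots,U_{N,n}A_{N,n}U_{N,n}^*)$ converges almost surely to the Brown measure of $P(a)$.
\end{corollary}

\section{Preliminaries}\label{sec:prelim}

\subsection{Determinants and ranks}
Let $(\cM,\tau)$ be a tracial von Neumann algebra. Matrices over $\cM$ carry the non-normalized trace $\Tr\otimes\tau$, and we put
\[
\log\Delta(y)=\lim_{\eta\downarrow0}\tfrac12(\Tr\otimes\tau)\log(y^*y+\eta),
\qquad
\rk_\epsilon y=(\Tr\otimes\tau)\,1_{(\epsilon,\infty)}(|y|),
\qquad \rk y=\rk_0y .
\]
The determinant is multiplicative. On a block triangular matrix it is the product of the determinants of the diagonal blocks, and $\log\Delta$ is harmonic along holomorphic families of invertible elements. The Brown measure of $T$ is the Laplacian of the subharmonic function $\frac1{2\pi}\log\Delta(T-z)$. For these facts see \cite{Brown}.

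We also use the inequality $\rk_\epsilon y\le\rk_\epsilon y'+\rk(y-y')$, see \cite{FK}. A square matrix over $\cM$ is injective if and only if it has dense range. The set $\sigma_p(T)$ of eigenvalues of $T\in\cM$ is countable, because the traces of the eigenspaces have sum at most one.

\subsection{Ultraproducts}
Let $\omega$ be a free ultrafilter on $\mathbb N$. The tracial ultraproduct $\cQ=\prod_\omega M_N(\IC)$ is a $\mathrm{II}_1$ factor. Whenever we work with $\cQ$, limits, $o(\cdot)$, ``bounded'' and ``for large $N$'' refer to $\omega$. We drop the index $N$, and denote bounded sequences by capital letters and their classes by the corresponding small letters.

The singular value decomposition gives the following facts. We have $m=0$ if and only if $M$ is the sum of a bounded sequence of rank $o(N)$ and a sequence of norm $o(1)$. If $m$ is surjective, a bounded perturbation of rank $o(N)$ makes $(MM^*)^{-1}$ bounded. For square $M$,
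\begin{equation}\label{eq:usc}
\lim\tfrac1N\log|\det M|\le\log\Delta(m),
\end{equation}
with equality if $M^{-1}$ is bounded.

\begin{lemma}\label{lem:subh}
Let $g_N$ be subharmonic on a domain $D$ and locally uniformly bounded above. Assume that $\lim g_N(z_N)>-\infty$ for some sequence $z_N$ which converges in $D$. Then $g_N$ converges along $\omega$ in $L^1_{\rm loc}(D)$ to a subharmonic function $g$, and $g(z')\ge\lim g_N(z_N')$ whenever $z_N'\to z'\in D$. If $g_N(z)=\frac1N\log|\det(M-zM')|$ with $M,M'$ bounded, then $g(z)\le\log\Delta(m-zm')$.
\end{lemma}

\begin{proof}
The convergence is the compactness theorem \cite[Theorem~4.1.9]{Hormander}. The first inequality follows by passing to the limit in the sub-mean inequality on small discs. For the second, bound $g_N$ by $\frac1{2N}\log\det(|M-zM'|^2+\eta)$, which converges locally uniformly, and let $\eta\downarrow0$.
\end{proof}

\subsection{Pencils and linearizations}
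\begin{notation}
Let $H=\IC^N$, and let $E=E_1\oplus\dots\oplus E_n$ be a Hilbert space of dimension $r$, with orthogonal projections $e_i$ onto the summands. A subspace $S\subseteq E$ is \emph{graded} if its projection $p_S$ commutes with all $e_i$. For a tuple $X$ we put
\[
\hat X=\sum_ie_i\otimes X_i,\qquad \|X\|=\max_i\|X_i\|,\qquad \rk X=\max_i\rk X_i .
\]
We denote by $\cU_k$ the compact set of unitary tuples $W$ with $\rk(W-1)\le k$. A \emph{pencil} is a map $L(X)=B+C\hat X$, where $B$ and $C$ are operators on $E\otimes H$. Pencils $l(x)=b+c\hat x$ over $\cM$ are defined in the same way.
\end{notation}

\begin{lemma}\label{lem:lin}
For every $P(a,x)$ there is a pencil $l_z(x)=b-ze+c\hat x$, where $e$ is a scalar matrix and the entries of $b,c$ are affine in $a$, with the following properties.

For invertible $x$, the matrix $l_z(x)$ is invertible, respectively injective, if and only if $P(a,x)-z$ is. For unitary $x$ we have $\Delta(l_z(x))=\Delta(P(a,x)-z)$. If $P$ contains no $x_i^{-1}$, these statements hold for all $x$. The size $r$ depends only on $P$.
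\end{lemma}

This is standard, see \cite[Appendix~B]{LS}. The form needed here is derived in Appendix~\ref{app:lin}.

\section{Perturbations of small rank}\label{sec:rank}

In this section $L$ is any pencil, $f=\det L$ and $\theta=1/(2r)$. The letter $K$ denotes constants which depend only on $r$ and $n$. We repeatedly use that a parameter which enters $L$ linearly, through a matrix of rank $j$, enters $f$ with degree at most $j$.

\begin{lemma}\label{lem:elem}
\begin{enumerate}[(i)]
\item Let $R\ge1$. Suppose that each $Z_i$ is the direct sum of an operator of norm at most $R$ on a subspace $I_i$ of dimension at most $m$ and the identity on $I_i^\perp$. Then $|f(XZ)|\le R^{rm}\max|f(XW)|$, where $W_i$ runs over the unitary group of $I_i$. In particular, if $U$ is unitary and $\rk Y\le k$, then
\begin{equation}\label{eq:unitarize}
|f(U+Y)|\le(1+\|Y\|)^{2rk}\max_{W\in\cU_{2k}}|f(UW)|.
\end{equation}
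\item If $q$ is a polynomial in $d$ variables, of degree at most $r$ in each, then for every $\zeta^0\in\mathbb T^d$
\[
\int_{\mathbb T^d}|q|^{-\theta}\le K^d|q(\zeta^0)|^{-\theta}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Use the singular value decomposition of $Z_i$ on $I_i$. Then $f$ has degree at most $\dim E_i$ in each singular value, and replacing these by unimodular numbers gives unitaries. Apply the inequality $|q(s)|\le R^{\deg q}\max_{\mathbb T}|q|$, valid for $|s|\le R$, in each variable. For \eqref{eq:unitarize} take $Z=1+U^*Y$, and let $I_i$ be spanned by the ranges of $U_i^*Y_i$ and its adjoint.

(ii) We have $\int_{\mathbb T}|\zeta-\lambda|^{-1/2}\le K(1+|\lambda|)^{-1/2}\le K|\zeta^0-\lambda|^{-1/2}$ for all $\lambda\in\IC$. For $d=1$, factor $q$ and apply H\"older's inequality. In general, integrate one variable at a time.
\end{proof}

\begin{proposition}\label{prop:haar}
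Let $U$ be a tuple of independent Haar unitaries. With probability at least $1-(N+1)e^{-\theta\sqrt N}$ we have, for all $1\le k\le N$,
\[
\max_{W\in\cU_k}|f(UW)|\le(KN/k)^{Kk}\,e^{\sqrt N}\,|f(U)|.
\]
\end{proposition}

\begin{proof}
For a set $I$ of $m$ coordinates, let $G_I$ be the group of unitary tuples which act only on these coordinates. Put $f_I(U)=\max_{W\in G_I}|f(UW)|$, and let $W^0$ be a maximizer. A Haar element $W$ of $G_I$ can be written as $W^0V\diag(\zeta)V^*$, with $V$ and $\zeta$ independent. By Weyl's formula and Hadamard's inequality, the density of $\zeta$ on $\mathbb T^{nm}$ is at most $(m^m/m!)^n\le e^{nm}$. Lemma~\ref{lem:elem}(ii), with $\zeta^0=1$, therefore gives
\[
\mathbb E_W|f(UW)|^{-\theta}\le K^mf_I(U)^{-\theta}.
\]
Since $UW$ is Haar distributed and $f_I(UW)=f_I(U)$, we obtain $\mathbb P(f_I(U)>\lambda|f(U)|)\le K^m\lambda^{-\theta}$. A union bound shows that, with the stated probability,
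\begin{equation}\label{eq:allI}
f_I(U)\le\Bigl(K^{|I|}\tbinom N{|I|}\Bigr)^{1/\theta}e^{\sqrt N}|f(U)|\qquad\text{for all }I.
\end{equation}

Now let $W\in\cU_k$ and $D_t=\diag(t_1,\dots,t_N)$. The polynomial
\[
g(t)=f\bigl(U(1+D_t(W-1)D_t)\bigr)
\]
has total degree at most $2rk$, so each of its monomials involves at most $2rk$ variables. Inclusion--exclusion gives
\[
f(UW)=g(1,\dots,1)=\sum_{|I'|\le2rk}\ \sum_{I\subseteq I'}(-1)^{|I'\setminus I|}g(1_I).
\]
We have $|g(1_I)|\le f_I(U)$ by Lemma~\ref{lem:elem}(i). Since $\sum_{j\le2rk}\binom Nj\le(eN/k)^{2rk}$, the claim follows from \eqref{eq:allI}.
\end{proof}

For deterministic $A$ and unitary $U$ we put
\begin{equation}\label{eq:Phi}
\Phi_{N,k}(z)=\tfrac1N\log\max_{W\in\cU_k}\bigl|\det\bigl(P(A,UW)-z\bigr)\bigr| .
\end{equation}
This function is subharmonic in $z$ and increasing in $k$.

\begin{corollary}\label{cor:rot}
Let $(m_N,\epsilon_N)$ be negligible, and let $W$ consist of independent $(m_N,\epsilon_N)$-rotations. There is a deterministic sequence $\rho_N\to0$ such that, for each $z$,
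\[
\tfrac1N\log\bigl|\det\bigl(P(A,UW)-z\bigr)\bigr|\ge\Phi_{N,m_N}(z)-\rho_N
\]
except on an event whose probability is summable in $N$.
\end{corollary}

\begin{proof}
Write $m=m_N$ and $F(W)=|\det(P(A,UW)-z)|$. Let $V^0D^0V^{0*}$ maximize $F$ on $\cU_m$, where $D_i^0=\diag(\zeta_i^0,1,\dots,1)$ and $\zeta_i^0\in\mathbb T^m$. Write the rotations as $VDV^*$.

By Lemma~\ref{lem:lin}, the function $V\mapsto F(VD^0V^*)$ is the modulus of the determinant of a pencil whose size depends only on $P$. It depends only on the first $m$ columns of each $V_i$, and multiplying $V$ by a suitable element of $\cU_{2m}$ turns these into the columns of $V^0_i$. Proposition~\ref{prop:haar} shows that $F(VD^0V^*)\ge e^{-o(N)}\max_{\cU_m}F$ outside an event of summable probability.

Next fix $V$. By Lemma~\ref{lem:lin} again, $F(VDV^*)$ is the modulus of a polynomial of degree at most $r$ in each of the $nm$ phases. Their joint density on the torus is at most $(\pi/\epsilon_N)^{nm}$. Lemma~\ref{lem:elem}(ii) and Markov's inequality give
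\[
F(VDV^*)\ge(\epsilon_N/K)^{Km}e^{-\sqrt N}F(VD^0V^*)
\]
except with probability $e^{-\theta\sqrt N}$. The prefactor is $e^{-o(N)}$.
\end{proof}

\section{A marriage theorem for pencils}\label{sec:hall}

\begin{definition}
Let $l(x)=b+c\hat x$ be a pencil over $\cM$. For graded $S$ consider the row $R_S=[\,bp_S\ \ cp_S\,]$. The pencil satisfies \emph{Hall's condition} if for every graded $S$ there is $\epsilon>0$ with $\rk_\epsilon R_S\ge\dim S$. It is \emph{indecomposable} if $\rk R_S>\dim S$ for all graded $S\ne0,E$.
\end{definition}

Both properties depend only on the joint $*$-distribution of the entries of $b$ and $c$. Hall's condition is necessary for $l$ to have an invertible value in any extension of $\cM$. Indeed $l(x)p_S=R_S\binom{1}{\hat x}p_S$, and this operator is bounded below on the range of $p_S$ when $l(x)$ is invertible. We now prove the converse in $\cQ$.

\subsection{Augmenting chains}
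The inverse in the next lemma may be arbitrarily large, and the lower bound does not depend on its size.

\begin{lemma}\label{lem:chain}
Let $L(X)=B+C\hat X$ be a bounded sequence of pencils whose class is indecomposable, and let $j_N=o(N)$. There is $\gamma>0$ such that the following holds for large $N$.

Let $W$ be a unitary tuple, let $F$ be a contraction on $E\otimes H$ of rank at most $j_N$, and assume that $M=B+C(\hat W+F)$ is invertible. Put $G=M^{-1}C$. Then for all $p,q\in E\otimes H$ there are $m\le r$ and operators $Y_l=e_{i_l}\otimes\xi_l\eta_l^*$, with $\|\xi_l\|,\|\eta_l\|\le1$, such that
\begin{equation}\label{eq:chain}
\Bigl|\sum_{\pi\in\mathfrak S_m}\langle Y_{\pi(m)}G\,Y_{\pi(m-1)}G\cdots G\,Y_{\pi(1)}p,\,q\rangle\Bigr|\ge\gamma\|p\|\,\|q\|.
\end{equation}
\end{lemma}

\begin{proof}
It suffices to take an arbitrary sequence of data $W,F,p,q$, with $p,q$ unit vectors, and to keep the left hand side away from zero. Write $p[\eta]=(1\otimes\eta^*)p$ and $G[\eta,\xi]=(1\otimes\eta^*)G(1\otimes\xi)$.

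A \emph{chain} of length $m$ consists of indices $i_1,\dots,i_m$ and vectors $\eta_1,\dots,\eta_m,\xi_1,\dots,\xi_{m-1}$ in the unit ball of $H$ such that
\[
p[\eta_l]=0\quad(l\ge2),\qquad G[\eta_l,\xi_j]=0\quad(l\ge j+2).
\]
Its \emph{value} is the vector
\[
s=e_{i_m}G[\eta_m,\xi_{m-1}]\,e_{i_{m-1}}\cdots e_{i_2}G[\eta_2,\xi_1]\,e_{i_1}p[\eta_1]\in E_{i_m}.
\]
For any choice of $\xi_m$, a permutation can contribute to \eqref{eq:chain} only if $\pi(1)=1$ and $\pi(t+1)\le\pi(t)+1$ for all $t$. Hence $\pi$ is the identity, and the sum equals $\langle s\otimes\xi_m,q\rangle$.

We construct sets of chains $\cC_1\subseteq\dots\subseteq\cC_r$ of bounded cardinality. Let $\cC_1$ consist of one chain of length one whose value has norm at least $r^{-1/2}$. Given $\cC_j$, let $\cF\subseteq H$ be the smallest subspace such that $E\otimes\cF$ contains $p$ and $G(E\otimes\xi)$ for all $\xi$ occurring in $\cC_j$. Its dimension is bounded. For each value $s$ of a chain in $\cC_j$ and each $i$, the compact set
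\[
\{e_iG[\eta,\xi]s:\ \|\xi\|,\|\eta\|\le1,\ \eta\perp\cF\}
\]
consists of values of one-step extensions of that chain. Choose in it a basis of its span which has maximal volume. By Cramer's rule, every element of the set is a combination of this basis with coefficients of modulus at most one. Adding the corresponding chains to $\cC_j$ gives $\cC_{j+1}$.

Let $\Xi_j$ be the matrix whose columns are the values of $\cC_j$. Then $\Xi_j\Xi_j^*$ commutes with the $e_i$. Let $S_{j,N}$ be the graded subspace spanned by those eigenvectors whose eigenvalues do not tend to zero, and let $S_j=\lim S_{j,N}$. Unit vectors of $S_{j,N}$ are bounded combinations of values of $\cC_j$, and all these values lie within $o(1)$ of $S_{j,N}$. Thus $0\ne S_1\subseteq S_2\subseteq\cdots$.

Suppose that $S_{j+1}=S_j=S\ne E$. By construction, $G[\eta,\xi]s$ lies within $o(1)$ of $S_{j+1,N}$, uniformly for unit vectors $s\in S_{j,N}$, $\xi\in H$ and $\eta\perp\cF$. Since $r$ is fixed, this means that
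\begin{equation}\label{eq:closed}
\bigl\|(p_{S_{j+1,N}^\perp}\otimes p_{\cF^\perp})\,G\,(p_{S_{j,N}}\otimes1)\bigr\|\to0 .
\end{equation}
Consider the vectors $y\in S_{j,N}\otimes H$ for which $v=Gy$ lies in $E\otimes\cF^\perp$ and satisfies $Fv=0$. They form a space of dimension at least $N\dim S-o(N)$. With $v'=\hat Wv-y$, the equation $Mv=Cy$ becomes
\[
Bv+Cv'=0,
\]
and the map $y\mapsto(v,v')$ is injective. If $(v,v')$ is a unit vector, then $y$ is bounded. By \eqref{eq:closed}, both $v$ and $y$ then lie within $o(1)$ of $S\otimes H$. So does $v'$, because $S$ is graded.

In the ultraproduct these spaces give a subprojection of $p_S\oplus p_S$, of trace at least $\dim S$, which is annihilated by $R_S$. Hence $\rk R_S\le\dim S$, contrary to the hypothesis.

It follows that $S_r=E$, that is, $\Xi_r\Xi_r^*$ is bounded away from zero. Therefore $\sum_s\|(s^*\otimes1)q\|^2$, summed over the boundedly many values of $\cC_r$, is bounded away from zero. A suitable choice of $s$ and $\xi_m$ proves \eqref{eq:chain}.
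\end{proof}

\subsection{Removing small singular values}
\begin{proposition}\label{prop:repair}
Let $L(X)=B+C\hat X$ be a bounded sequence of pencils. Assume that it is block diagonal with respect to a fixed decomposition of $E$ into orthogonal graded subspaces, and that the classes of the blocks are indecomposable. Assume also that $(BB^*+CC^*)^{-1}$ is bounded and that $l(1)$ is injective. Then for every $\kappa>1$ there are unitary tuples $W$ such that $L(W)^{-1}$ is bounded and
\begin{equation}\label{eq:repair}
\log\Delta(l(w))-\log\kappa\cdot\lim\tfrac1N\rk(W-1)\ \ge\ \log\Delta(l(1)).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: an auxiliary perturbation.} Put $M_0=L(1)$. Let $\delta_N\to0$ so slowly that $\frac1N\sum\log s\to\log\Delta(l(1))$, where the sum runs over the singular values $s>\delta_N$ of $M_0$. Let $\mathcal R$ and $\mathcal L$ be the right and left singular subspaces of the remaining singular values. They have dimension $o(N)$, because $l(1)$ is injective.

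Since $(M_0M_0^*+CC^*)^{-1}$ is bounded, $C^*$ is uniformly bounded below on $\mathcal L$. Let $F_0$ be a block diagonal partial isometry from $\mathcal R$ onto $C^*\mathcal L$. Then $M_0+CF_0$ agrees with $M_0$ on $\mathcal R^\perp$, which it maps onto $\mathcal L^\perp$. Its corner from $\mathcal R$ to $\mathcal L$ has a bounded inverse. Hence $M_0+CF_0$ is invertible and
\begin{equation}\label{eq:start}
\lim\tfrac1N\log|\det(M_0+CF_0)|=\log\Delta(l(1)).
\end{equation}

\emph{Step 2: a maximization.} Put $j_N=\rk F_0+1$, and let $\gamma$ be a constant from Lemma~\ref{lem:chain} which is valid for all blocks. Call $F$ \emph{allowed} if it is a block diagonal partial isometry of rank at most $j_N$. For a constant $\Lambda>1$ to be fixed below, let $(W,F)$ maximize
\begin{equation}\label{eq:max}
|\det(B+C(\hat W+F))|\;\kappa^{-\rk(W-1)}\,\Lambda^{-\rk F}
\end{equation}
over unitary $W$ and allowed $F$. The maximum exists by upper semicontinuity, and it is positive by Step 1. Put $M=B+C(\hat W+F)$ and $G=M^{-1}C$.

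Let $y,y'$ be unit vectors in one block such that $F'=F\pm yy'^*$ is allowed, and put $\lambda=\Lambda^{\rk F'-\rk F}$. Apply Lemma~\ref{lem:chain} in this block to $p=Gy$ and $q=G^*y'$. With $Y(t)=\sum_lt_lY_l$, acting on all blocks, define
\[
\phi(t)=\det\bigl(1+GY(t)\bigr),\qquad\psi(t)=\det\bigl(1+GY(t)\pm Gyy'^*\bigr).
\]
On the unit polydisc, \eqref{eq:unitarize} and maximality give $|\phi|\le K_\kappa$ and $|\psi|\le K_\kappa\lambda$, where $K_\kappa\ge1$ depends only on $\kappa$ and $r$. As $\phi(0)=1$, Schwarz's lemma gives $|\phi|\ge1/2$ on the polydisc of radius $1/(4K_\kappa)$. On that polydisc
\[
\psi(t)/\phi(t)=1\pm\bigl\langle(1+GY(t))^{-1}Gy,\,y'\bigr\rangle .
\]
Up to sign, the coefficient of $t_1\cdots t_m$ in this function is the sum in \eqref{eq:chain}. Cauchy's estimates yield
\begin{equation}\label{eq:two}
|1\pm\langle Gy,y'\rangle|\le K_\kappa'\lambda,\qquad\gamma\|Gy\|\,\|G^*y'\|\le K_\kappa'\lambda,
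\end{equation}
where $K_\kappa'$ also depends only on $\kappa$ and $r$. Fix $\Lambda>K_\kappa'\max(2,4/\gamma)$.

\emph{Step 3: conclusion.} Suppose that $F\ne0$. Take $y'$ in the initial space of a block of $F$, put $y=Fy'$, and choose the minus sign. Then $\lambda=1/\Lambda$. The first inequality in \eqref{eq:two} gives $|\langle Gy,y'\rangle|\ge1/2$, so that $\|Gy\|\,\|G^*y'\|\ge1/4$. This contradicts the second inequality. Hence $F=0$.

Now all unit vectors $y,y'$ in a common block can be used, and \eqref{eq:two} gives $\|G\|^2\le K_\kappa'\Lambda/\gamma$. Thus $M^{-1}C=G$ and $M^{-1}B=1-G\hat W$ are bounded. Since $(BB^*+CC^*)^{-1}$ is bounded, so is $M^{-1}$. Finally, \eqref{eq:repair} follows from \eqref{eq:start} by comparing the values of \eqref{eq:max} at $(W,0)$ and $(1,F_0)$.
\end{proof}

\begin{theorem}[Marriage theorem]\label{thm:hall}
Let $l$ be a pencil over $\cQ$ which is injective at some unitary tuple $u$. Then $l$ satisfies Hall's condition if and only if $l(w)$ is invertible for some unitary tuple $w\in\cQ^n$.
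\end{theorem}

\begin{proof}
Only sufficiency remains to be shown. Replacing $c$ by $c\hat u$, we may assume that $u=1$.

Suppose that $\rk R_S=\dim S$ for some graded $S\ne0,E$. Since $M_r(\cQ)$ is a factor, after multiplying $l$ on the left by a unitary we may assume that the range projection of $R_S$ is $p_S$. Then $b$ and $c$ are upper triangular with respect to $S\oplus S^\perp$. Both diagonal blocks are injective at $1$, and the first one clearly satisfies Hall's condition. So does the second. Indeed, for graded $S'\subseteq S^\perp$ its row is obtained from $R_{S\oplus S'}$ by deleting the rows indexed by $S$, and this lowers $\rk_\epsilon$ by at most $\dim S$.

After finitely many such steps $l$ is block triangular, and its diagonal blocks are indecomposable and satisfy Hall's condition. For the whole space of a block, this condition says that $bb^*+cc^*$ is invertible. We can therefore lift the blocks to pencils whose direct sum satisfies the hypotheses of Proposition~\ref{prop:repair}. The resulting $w$ makes all diagonal blocks invertible, and hence $l(w)$ as well.
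\end{proof}

\section{Continuation of determinants}\label{sec:transfer}

\begin{definition}
A bounded sequence $M$ of square matrices is \emph{exact} if its class $m$ is invertible and equality holds in \eqref{eq:usc}.
\end{definition}

For example, $J_N-z$ has an invertible class when $|z|<1$, but it is not exact. The next proposition says that one exact value of a pencil controls all its other values, up to a perturbation of rank $o(N)$.

\begin{proposition}\label{prop:transfer}
Let $L$ be a bounded sequence of pencils, and assume that $L(V)$ is exact for some bounded $V$. Then for every bounded $X$ there is a bounded $Y$ with $\rk Y=o(N)$ and
\[
\lim\tfrac1N\log|\det L(X+Y)|\ge\log\Delta(l(x)).
\]
\end{proposition}

\begin{proof}
We may assume that $\Delta(l(x))>0$. Put $M=L(V)$, and choose a bounded $F$ of rank $o(N)$ such that $\tilde M=M+F$ has a bounded inverse. Let $\Gamma=\tilde M^{-1}C$, with class $g$.

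Choose a maximal flag of graded subspaces $S$ with $gp_S=p_Sgp_S$, and decompose $E$ into its successive orthogonal differences. The strictly lower triangular part of $\Gamma$ has class zero, so it is the sum of a term of rank $o(N)$ and a term of norm $o(1)$. Choose a projection $Q$ on $H$, of corank $o(N)$, such that $\hat Q=1\otimes Q$ annihilates the first of these terms and also $\tilde M^{-1}F$, from both sides. Put $\Gamma'=\hat Q\Gamma\hat Q$. It has class $g$, and its strictly lower triangular part has norm $o(1)$.

For every tuple $Z$, the matrix
\[
\tilde M^{-1}L(V+QZQ)=1-\tilde M^{-1}F+\Gamma\hat Q\hat Z\hat Q
\]
is block triangular with respect to $1-\hat Q$ and $\hat Q$. This gives the identity
\begin{equation}\label{eq:factor}
\det L(V+QZQ)=\det M\cdot\det(1+\Gamma'\hat Z).
\end{equation}

Let $\Gamma^d$ be the block diagonal part of $\Gamma'$. For a tuple $W$ put $Z=X-V+W-1$, and regard $L'(W)=1+\Gamma^d\hat Z$ as a pencil in $W$. Let $S$ be a proper nonzero graded subspace of one block, and let $g'$ be the corresponding block of $g$. Column operations give
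\[
\rk R_S=\rk[\,p_S\ \ g'p_S\,]=\dim S+\rk\bigl((1-p_S)g'p_S\bigr)>\dim S,
\]
because the flag is maximal. The coefficient row of $L'$ has a bounded right inverse, and $\Delta(m)\Delta(l'(1))=\Delta(l(x))>0$. Hence Proposition~\ref{prop:repair} applies to $L'$.

Let $\delta>0$. The quantity $\Delta(l'(w))$ is bounded uniformly over unitary $w$. So for large $\kappa$ we obtain $W$ such that $\rk(W-1)\le\delta N$, the inverse of $L'(W)$ is bounded, and $\Delta(l'(w))\ge\Delta(l'(1))$. Up to an error of norm $o(1)$, the matrix $1+\Gamma'\hat Z$ is block triangular with diagonal $L'(W)$. Its inverse is therefore bounded as well. By \eqref{eq:factor} and the exactness of $M$,
\[
\lim\tfrac1N\log|\det L(V+QZQ)|=\log\Delta(m)+\log\Delta(l'(w))\ge\log\Delta(l(x)).
\]
The tuple $Y=V+QZQ-X$ has rank at most $\delta N+o(N)$ and norm at most $2\|X-V\|+2$. A diagonal argument as $\delta\to0$ completes the proof.
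\end{proof}

Now let $(A_N,U_N)\to(a,u)$ be as in Theorem~\ref{thm:general}(i). Put $T=P(a,u)$ and $h(z)=\log\Delta(T-z)$, and recall the definition \eqref{eq:Phi}.

\begin{proposition}\label{prop:Phi}
There is $k_N=o(N)$ such that $(h-\Phi_{N,k_N})_+\to0$ in $L^1_{\rm loc}(\Omega)$, in the ordinary sense.
\end{proposition}

\begin{proof}
Fix $\omega$, and let $L_z$ be the linearization of Lemma~\ref{lem:lin} evaluated at $A_N$. Let $\cO$ be the open set of those $z$ for which $l_z(v)$ is invertible for some $v\in\cQ^n$. For $z\notin\Sigma$ the pencil $l_z$ satisfies Hall's condition. By Theorem~\ref{thm:hall}, $\cO$ contains $\Omega\setminus\sigma_p(T)$. The latter set is connected, because $\sigma_p(T)$ is countable.

Let $\cO'\subseteq\cO$ be the set of $z$ for which there are $z_N\to z$ and a bounded $V$ such that $L_{z_N}(V)$ is exact. It contains all large $z$, since for these $L_z(U)^{-1}$ is bounded.

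Every point of $\cO$ lies in an open disc $D$ on which $l_z(v)$ is invertible for one fixed $v$. Suppose that $D$ contains a point $z^0\in\cO'$, with associated sequence $z_N$. Proposition~\ref{prop:transfer} gives a representative $V'$ of $v$ such that the functions $g_N(z)=\frac1N\log|\det L_z(V')|$ satisfy
\[
\lim g_N(z_N)\ge\log\Delta(l_{z^0}(v)).
\]
By Lemma~\ref{lem:subh}, they converge in $L^1_{\rm loc}(D)$ to a subharmonic function. This function is dominated by the harmonic function $\log\Delta(l_z(v))$ and agrees with it at $z^0$. By the maximum principle the two coincide. Hence every $z\in D$ is the limit of points $z_N'$ with $g_N(z_N')\to\log\Delta(l_z(v))$, and $D\subseteq\cO'$. Thus $\cO'$ is open and closed in $\cO$, and it contains $\Omega\setminus\sigma_p(T)$.

Fix $\delta>0$ and $z\in\Omega\setminus\sigma_p(T)$, with associated sequence $z_N$. Proposition~\ref{prop:transfer} with $X=U$, followed by \eqref{eq:unitarize}, shows that $\lim\Phi_{N,\delta N}(z_N)\ge h(z)$. By Lemma~\ref{lem:subh}, the $L^1_{\rm loc}$ limit of $\Phi_{N,\delta N}$ is at least $h$ almost everywhere on $\Omega$. As $\omega$ was arbitrary, $(h-\Phi_{N,\delta N})_+\to0$ in $L^1_{\rm loc}(\Omega)$ in the ordinary sense. It remains to let $\delta\to0$ sufficiently slowly.
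\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Put $g_N(z)=\frac1N\log|\det(T_N-z)|$. We claim that in both cases, almost surely, $T_N\to T$ in $*$-distribution and
\begin{equation}\label{eq:final}
\liminf_{N\to\infty}\bigl(g_N(z)-\Phi_{N,k_N}(z)\bigr)\ge0\quad\text{for almost every }z,
\end{equation}
with $k_N$ as in Proposition~\ref{prop:Phi}.

In case (i), the first assertion holds because $\rk(W_N-1)=o(N)$. The second follows from Corollary~\ref{cor:rot}, the Borel--Cantelli lemma and Fubini's theorem.

In case (ii), almost sure asymptotic freeness \cite[Section~4.3]{HP} gives $(A_N,U_N)\to(a,u)$. Proposition~\ref{prop:Phi} therefore applies to almost every realization, with a random sequence $k_N$. The estimate of Proposition~\ref{prop:haar} holds for all $k$ simultaneously, so it yields \eqref{eq:final} in the same way.

Fix such a realization. Along any ultrafilter, $g_N$ converges in $L^1_{\rm loc}(\IC)$ to a function $g\le h$, by Lemma~\ref{lem:subh}. Proposition~\ref{prop:Phi} and \eqref{eq:final} show that $g\ge h$ almost everywhere on $\Omega$. This proves \eqref{eq:conv}. If $\IC\setminus\Omega$ has area zero, then $g=h$ almost everywhere on $\IC$. The remaining statements follow by taking Laplacians, since all the measures are supported in a fixed disc.
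\end{proof}

\section{The fixed spectrum of polynomials in conjugates}\label{sec:dich}

\begin{theorem}\label{thm:dich}
Let $a\in\cQ^n$, and let $P$ be non-degenerate for $a$. Then the fixed spectrum of $P(x_1a_1x_1^{-1},\dots,x_na_nx_n^{-1})$ is countable.
\end{theorem}

\begin{proof}
Let $\beta_0+\beta_1\hat Z$ be a linearization of $P(Z)-z$. Its coefficients are scalar matrices, and $\beta_0$ depends on $z$. On $E\oplus E$ consider the pencil
\[
l(x)=\begin{bmatrix}-\hat a&1\\ \beta_0\hat x&\beta_1\hat x\end{bmatrix}.
\]
A column operation reduces it to the direct sum of an identity and $\beta_0\hat x+\beta_1\hat x\hat a$. So for invertible $x$ it is invertible, respectively injective, exactly when $P(xax^{-1})-z$ is. By Theorem~\ref{thm:hall}, Hall's condition fails at every $z\in\Sigma\setminus\sigma_p(P(a))$.

Let $\mathcal E$ be the countable set consisting of $\sigma_p(P(a))$ and all numbers $P(\lambda)$ with $\lambda_j\in\sigma_p(a_j)\cup\{0\}$. Take $z\in\Sigma\setminus\mathcal E$, and let $S=\bigoplus_jS_j$, with $S_j\subseteq E_j\oplus E_j$, be a graded subspace at which Hall's condition fails.

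The row $R_S$ is the direct sum of the scalar matrix $[\,\beta_0\ \ \beta_1\,]|_S$ and the matrix polynomials $[\,-t\ \ 1\,]|_{S_j}$ evaluated at $t=a_j$. Let $\rho_0$ be the rank of the scalar matrix, and let $q_{j1}\mid q_{j2}\mid\cdots$ be the nonzero entries in the Smith form of the $j$th matrix polynomial. For a tuple $Z$ of operators or matrices put
\[
\rho(Z)=\rho_0+\sum_{j,k}\rk q_{jk}(Z_j),
\]
with ranks normalized so that $\rk1=1$. Then $\rk R_S=\rho(a)$. The failure of Hall's condition means that $\rho(a)\le\dim S$, and that in case of equality some $q_{jk}(a_j)$ has non-closed range. On the other hand, the necessity of Hall's condition, with $Z$ in place of $a$, shows that
\begin{equation}\label{eq:rho}
z\notin\sigma(P(Z))\quad\Longrightarrow\quad\rho(Z)\ge\dim S .
\end{equation}

We choose scalars $\lambda_j$ as follows. If some $q_{jk}(a_j)$ has a kernel, take the least such $k$, and let $\lambda_j$ be a root of $q_{jk}$ which is an eigenvalue of $a_j$. Otherwise put $\lambda_j=0$. By divisibility, $\rk q_{jk}(\lambda_j)\le\rk q_{jk}(a_j)$ for all $j,k$. Since $z\ne P(\lambda)$, we obtain
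\[
\dim S\le\rho(\lambda)\le\rho(a)\le\dim S .
\]
Equality holds term by term, so each $q_{jk}(a_j)$ is either zero or injective. Moreover some $q_{ik}(a_i)$ is injective but not invertible. It has a root $\mu\in\sigma(a_i)\setminus\sigma_p(a_i)$, and in particular $a_i$ is not algebraic.

If $Z$ is admissible, then $\rk q_{jk}(Z_j)\le\rk q_{jk}(a_j)$ for all $j,k$. One of these inequalities is strict when $\mu\in\sigma(Z_i)$. By \eqref{eq:rho},
\begin{equation}\label{eq:force}
Z\text{ admissible and }\mu\in\sigma(Z_i)\quad\Longrightarrow\quad z\in\sigma(P(Z)).
\end{equation}

Suppose now that $\Sigma$ is uncountable. Then \eqref{eq:force} holds, with one index $i$, for infinitely many $z$ and corresponding numbers $\mu_z$. Fix admissible scalars for the variables $j\ne i$, and let $f$ be the resulting polynomial in the $i$th variable. Then $f(\mu_z)=z$, so $f$ is not constant.

Let $Z$ be admissible of size $d$, and suppose that $Z_i$ has the eigenvalues $\mu_z$ for $d$ distinct values of $z$. By \eqref{eq:force}, these values of $z$ are the eigenvalues of $P(Z)$. They are also the eigenvalues of $f(Z_i)$. Such matrices $Z_i$ are Zariski dense in $M_d(\IC)$. Hence $P(Z)$ and $f(Z_i)$ have the same characteristic polynomial for all admissible $Z$, and $P$ is degenerate.
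\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:free}]
The complement of a countable compact set is connected and has full measure. Theorem~\ref{thm:main} thus follows from Theorem~\ref{thm:dich} and Theorem~\ref{thm:general}(i), with $U_N=1$.

For the corollary, first conjugate the $A_{N,i}$ by a fixed typical realization of independent Haar unitaries, so that they converge jointly. The inverses of these unitaries can be absorbed into the $U_{N,i}$. Then apply Theorem~\ref{thm:dich} and Theorem~\ref{thm:general}(ii).
\end{proof}

\begin{lemma}\label{lem:nonalg}
If no $a_i$ is algebraic, every degenerate polynomial is a polynomial in a single variable.
\end{lemma}

\begin{proof}
All matrix tuples are admissible. Let $i$ be as in Definition~\ref{def:deg}, and suppose that $P$ has positive degree in the other variables. Scaling these variables does not change the spectrum of $P(Z)$. Hence the part of $P$ of top degree in them is nilpotent on all matrices. By a second scaling, so is the leading homogeneous component $P_0$ of that part.

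Let $X_{j_1}\cdots X_{j_d}$ be a monomial occurring in $P_0$. With matrix units indexed by $\mathbb Z/d$, put $Z_j=\sum_{t:\,j_t=j}e_{t,t+1}$. Then $P_0(Z)$ is diagonal, and its first entry is the coefficient of this monomial. So $P_0(Z)$ is not nilpotent, a contradiction.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Sums, products and commutators}
Let $a_1$ and $a_2$ be non-scalar. Then
\[
X+Y,\qquad XY,\qquad XY+YX,\qquad i(XY-YX),\qquad X+i(XY-YX),
\]
which all appear in \cite{LS}, are non-degenerate. Indeed, degeneracy in the first variable would make the traces of $P$ and $P^2$ invariant under conjugation of $Z_2$ alone. Take $Z_2$ admissible and non-scalar, and $Z_1$ generic. Invariance then fails for $\Tr P$ in the second and third cases, and for $\Tr P^2$ in the others. The same argument applies to the second variable. So Theorem~\ref{thm:main} holds for these polynomials and arbitrary pairs of matrices with non-scalar limits, in any relative position.

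\subsection{Families of matrices}
Let $a'$ and $a''$ be two families in $\cM$, closed under adjoints, and consider $P(x_1a'x_1^{-1},x_2a''x_2^{-1})$. Embed $\cM$ as $\cM\otimes1$ in the crossed product of $\cM\bar\otimes\cM$ by the flip. Taking $x_1=1$ and for $x_2$ the flip gives
\[
\Sigma\subseteq\sigma\bigl(P(a'\otimes1,1\otimes a'')\bigr).
\]
In particular, $\Sigma\subseteq\{0\}$ for every $P$ in the ideal generated by the commutators between the two families. Theorem~\ref{thm:general} then gives weak convergence with no further hypothesis.

\subsection{Representations of free groups}
For $P$ in the group algebra of $\mathbb F_n$ we have $\Sigma\subseteq\{P(1,\dots,1)\}$. Take any sequence of unitary representations whose normalized characters converge, for instance permutation representations whose Schreier graphs have growing girth. After multiplying the generators by rotations as in Theorem~\ref{thm:general}(i), the eigenvalue distribution of $P$ converges to its Brown measure for the limiting character.

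\subsection{Sharpness}\label{ssec:sharp}
Let $P=X+Y$ and $A_{N,1}=A_{N,2}=J_N$. Without rotations all eigenvalues vanish. With the rotations of Theorem~\ref{thm:main} they become equidistributed on the circle of radius $2$, although both summands remain nilpotent.

No single sequence $k_N=o(N)$ works for all models. Given such a sequence, choose $\ell_N\to\infty$ with $k_N\ell_N=o(N)$. Let $A_{N,1}=A_{N,2}$ be a direct sum of nilpotent Jordan blocks of size $\ell_N$ and at most one shorter block. The limit is still a Haar unitary. But after conjugation by any element of $\cU_{k_N}$, the sum $T_N$ satisfies $\rk T_N^{\ell_N}\le4k_N\ell_N=o(N)$. Its eigenvalue distribution therefore tends to $\delta_0$.

Finally let $P(a,x)=a_1$ and $A_{N,1}=J_N$. Then $\Sigma$ is the unit circle and all eigenvalues lie at the origin. Hence $\Omega$ cannot be replaced by $\IC\setminus\Sigma$ in Theorem~\ref{thm:general}. The theorem makes no assertion about the polynomial hull of $\Sigma$ when this hull has positive area.

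\appendix
\section{Linearizations}\label{app:lin}

\begin{proof}[Proof of Lemma~\ref{lem:lin}]
Write each monomial of $P$ as $y_d\cdots y_1$, where each $y_j$ is one of the letters $a_k$, $x_i$, $x_i^{-1}$ or $1$. Insert factors $1$ at the right end and between any two consecutive letters of the form $x_i^{\pm1}$.

Introduce one common unknown $v_0$, and unknowns $v_1,\dots,v_d$ for each monomial. To the letter $y_j$ assign the row $x_iv_j-v_{j-1}$ if $y_j=x_i^{-1}$, and the row $v_j-y_jv_{j-1}$ otherwise. The first row of the matrix is $-zv_0$ plus the sum of the last unknowns of all monomials, each multiplied by the coefficient of its monomial.

Because of the inserted factors, each unknown is multiplied by at most one $x_i$. We place it in $E_i$ in that case, and in $E_1$ otherwise. The resulting matrix has the form $b-ze+c\hat x$.

Deleting its first row and column leaves a triangular matrix $\Theta$. The diagonal entries of $\Theta$ are $1$, except for an entry $x_i$ at each occurrence of $x_i^{-1}$. The Schur complement of $\Theta$ is $P(a,x)-z$. Thus $l_z(x)$ is obtained from $(P(a,x)-z)\oplus\Theta$ by multiplication with unipotent triangular matrices, and all assertions follow.
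\end{proof}

\end{document}
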